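\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition*}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fh}{\mathfrak{h}}
\renewcommand{\d}{\,\mathrm{d}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Isom}{\operatorname{Isom}}
\newcommand{\Ad}{\operatorname{Ad}}
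\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Absolute continuity without spectral gap]
{Absolute continuity of stationary measures without spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a self-similar measure on $\R^d$, $d\geq 3$, whose rotation parts generate a dense subgroup of $\SO(d)$ is absolutely continuous once its contraction ratios are close enough to $1$. Lindenstrauss and Varj\'u obtained this under a spectral gap assumption. We also prove that every random walk on the isometry group of real hyperbolic space which is weakly close to an absolutely continuous one has an absolutely continuous Furstenberg measure. As a further application, the integrated density of states of the one-dimensional Anderson--Bernoulli model is $C^1$ in the bulk at every sufficiently small coupling. No arithmetic or genericity assumption is made. The proofs rest on a substitute for local spectral gap which is valid in every connected perfect Lie group.
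\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to remove the spectral gap hypothesis, and with it all arithmetic hypotheses, from several theorems on the absolute continuity of stationary measures. Recall that if $\mu$ is a probability measure on a group acting on a space $X$, then a probability measure $\nu$ on $X$ is {\it $\mu$-stationary} if $\mu*\nu=\nu$. When $\mu$ is carried by finitely many contracting similarities of $\R^d$, there is exactly one such $\nu$, called a {\it self-similar measure}.

Lindenstrauss and Varj\'u \cite{LV16} showed that in dimension $d\geq 3$ a self-similar measure with contraction ratios close to $1$ is absolutely continuous, provided that the rotation parts act on $\SO(d)$ with spectral gap. Their tool is a norm estimate for averaging operators on the group $\Isom(\R^d)=\R^d\rtimes\SO(d)$. Boutonnet and Ioana \cite{BI20} found a short proof of this estimate. Under the same proviso, they deduced that dense subgroups of $\Isom(\R^d)$ have the local spectral gap property of \cite{BISG17}. The proviso holds for rotations with algebraic entries generating a dense subgroup \cite{BG08,BdS16}. Without algebraicity it is a well-known conjecture, which is open even for Haar random rotations (see \cite{GJS99,PS26}).

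Our first result says that absolute continuity does not depend on this conjecture.

\begin{main}\label{A}
Let $d\geq 3$, let $U_1,\dots,U_k\in\SO(d)$ generate a dense subgroup, and let $(p_1,\dots,p_k)$ be a probability vector with positive entries. Then there is $r_0<1$ with the following property.

If $r_1,\dots,r_k\in(r_0,1)$, $v_1,\dots,v_k\in\R^d$, and the maps $x\mapsto r_jU_jx+v_j$ have no common fixed point, then their self-similar measure with weights $p_j$ has a density in $L^2(\R^d)$.
\end{main}

For $d=1$, the corresponding statement includes the open problem of whether all Bernoulli convolutions with parameter near $1$ are absolutely continuous. Kittle and Kogler \cite{KK24} have given criteria for absolute continuity which avoid spectral gap, building on \cite{Va19}. These require a separation condition, which is verified for algebraic parameters.

The same difficulty arises for Furstenberg measures. From now on, $G=\SO^+(d+1,1)$ denotes the group of orientation-preserving M\"obius transformations of the sphere $\bS^d$, where $d\geq1$. For $d=1$ this is $\PSL_2(\R)$ acting on the projective line.

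\begin{main}\label{B}
\begin{enumerate}
\item Let $\cK\subset G$ be compact and let $\mu_0$ be an absolutely continuous probability measure on $\cK$. If a probability measure $\mu$ on $\cK$ is close enough to $\mu_0$ in the weak topology, then every $\mu$-stationary measure on $\bS^d$ has a density in $L^2(\bS^d)$.
\item Let $Y_1,\dots,Y_k$ generate the Lie algebra of $G$. Then, for every small enough $\eps>0$, the same conclusion holds for $\mu=\frac1{2k}\sum_j(\delta_{\exp(\eps Y_j)}+\delta_{\exp(-\eps Y_j)})$.
\end{enumerate}
\end{main}

Finitely supported measures with absolutely continuous Furstenberg measure were obtained for almost every parameter in certain families in \cite{BPS12}, and under algebraicity or Diophantine conditions in \cite{Bo12a,BQ18,Ko22,Ki23}. By Theorem \ref{B}, there is a non-empty weakly open set of measures on $\cK$ with no exceptions at all.

Next, let $(v_j)_{j\in\Z}$ be independent, identically distributed, bounded and non-constant real random variables. The {\it Anderson model} is the operator on $\ell^2(\Z)$ given by
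\[(H_\lambda\varphi)(j)=\varphi(j+1)+\varphi(j-1)+\lambda v_j\varphi(j).\]
Its {\it integrated density of states} is the distribution function of the expected spectral measure of $\delta_0$.

\begin{main}\label{C}
For every compact interval $I\subset(-2,2)$ there is $\lambda_0>0$ such that, for all $0<\lambda<\lambda_0$, the integrated density of states of $H_\lambda$ is continuously differentiable on $I$.
\end{main}

The case of main interest is that of Bernoulli variables $v_j=\pm1$. There the density of states has a singular part at large coupling \cite{CKM87}. At small coupling, H\"older continuity with exponent tending to $1$ was proved in \cite{Bo12b,HV17}. Bourgain \cite{Bo14} proved differentiability for a class of small algebraic $\lambda$, by means of a spectral gap. To our knowledge, absolute continuity for all small $\lambda$ was not known.

All three theorems will follow from one criterion. For $A\geq1$, let $\cR_A$ be the set of probability densities $F$ on $\bS^d$ which, for every $s\geq1$, can be written as
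\begin{equation}\label{reg}
F=F_1+F_2,\qquad \|F_1\|_\infty+\Lip(F_1)\leq Ae^{s/2},\qquad \|F_2\|_2\leq As^{-4}.
\end{equation}
By the Arzel\`a--Ascoli theorem, $\cR_A$ is a compact subset of $L^2(\bS^d)$.

\begin{definition*}
A sequence $(\mu_i)$ of probability measures on a compact subset of $G$ is {\it admissible} if there are a closed connected subgroup $H<G$ and positive measures $\pi_i$ on $G\times H$ such that:
\begin{enumerate}[label=(\roman*)]
\item the Lie algebra of $H$ is perfect, and some $H$-orbit in $\bS^d$ omits at most one point;
\item the images of $\pi_i$ under $(g,h)\mapsto g$ and $(g,h)\mapsto hg$ are both at most $\mu_i$;
\item $\pi_i$ converges weakly to a non-zero measure whose projection to $H$ is absolutely continuous.
\end{enumerate}
\end{definition*}

We will take $H=\Isom(\R^d)$ for Theorem \ref{A}, and $H=G$ for Theorems \ref{B} and \ref{C}.

\begin{main}\label{D}
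Let $(\mu_i)$ be an admissible sequence, no member of which is carried by a compact subgroup. Let $\nu_i$ be a non-atomic $\mu_i$-stationary measure on $\bS^d$. Assume that $\nu_i$ converges weakly to a measure with Lipschitz density.

Then there is $A\geq 1$ such that $\nu_i$ has a density in $\cR_A$ for all large $i$.
\end{main}

Perfectness cannot be dropped. Indeed, consider the maps $x\mapsto x/2+v$ of $\R$, with $v$ in a finite subset of $q^{-1}\Z$. The Fourier transform of the stationary measure is constant along the sequence $(2^mq)_{m\geq0}$, and this constant is non-zero for generic weights. This remains so however well the law of $v$ approximates a smooth one.

Let us explain the proof. The part of a stationary measure which oscillates at scale $e^{-N}$ gives rise to an approximate martingale of length about $N$. By orthogonality of the increments, it yields a function which is almost invariant, with mean square error $O(1/N)$. Local spectral gap would exclude any small error, but we only need to exclude errors of this size. This is done in Theorem \ref{maintech}. Its key step, Lemma \ref{halving}, divides the logarithm of the frequency by $2$ and multiplies the error by at most $2$, up to negligible terms. The product of the two quantities thus stays bounded until we reach a fixed large frequency, where weak convergence gives a contradiction. Any constant larger than $2$ would break the argument.

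The idea of lowering the frequency by multiplying an almost invariant function by the conjugate of another comes from \cite[Section 3]{LV16} and \cite[Section 3]{BI20}. Gaps of size a negative power of the logarithm of the frequency were obtained for compact groups in \cite{Do02,Va13}. We need the first power, for non-compact groups, and with respect to a rough weight.

We do not prove the spectral gap conjecture. Accordingly, we only obtain $L^2$ densities, whereas a spectral gap gives differentiable ones. The constants $r_0$ and $\lambda_0$ come from compactness arguments and are not computed.

\section{Preliminaries}

\subsection{General notations}
The letters $C$ and $c$ denote positive constants which may change from line to line, and $a\asymp b$ means $ca\leq b\leq Ca$. The norm of a signed measure is its total variation. We write $X=\bS^d\subset\R^{d+1}$, with surface measure $\mathrm{d}x$. A {\it ball} is a set $Q=\{x\in X:|x-x_Q|\leq r\}$ with $0<r\leq2$, and $CQ$ denotes the concentric ball of radius $\min(Cr,2)$.

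The group $G$ acts on the closed unit ball of $\R^{d+1}$, preserving the hyperbolic metric on its interior. Let $g'(x)>0$ be the conformal derivative of $g$ at $x\in X$. We will use the classical formulas
\begin{equation}\label{mob}
|gx-gy|^2=g'(x)g'(y)|x-y|^2,\qquad (g^{-1})'(x)=\frac{1-|p|^2}{|p-x|^2},\quad\text{where }p=g(0).
\end{equation}
Through stereographic projection, the orientation-preserving similarities of $\R^d$ form a subgroup of $G$.

\subsection{Smoothing operators}
Fix a smooth non-increasing function $\psi\geq0$ on $[0,\infty)$, equal to $1$ near $0$ and supported in $[0,1]$. Let $S_t$ and $W_t$ be the operators on $X$ with symmetric kernels
\[a_te^{dt}\psi(e^t|x-y|)\qquad\text{and}\qquad b_te^{dt}(1+e^t|x-y|)^{-d-2},\]
normalized so that $S_t1=W_t1=1$. For $t\geq0$, each of $a_t$ and $b_t$ is a positive constant plus $O(e^{-t})$, and has bounded derivative. The logarithm of the kernel of $W_t$ is $Ce^t$-Lipschitz in $x$ and $y$, and $C$-Lipschitz in $t$.

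\begin{lemma}\label{covariance}
Let $P$ be $S$ or $W$, let $g$ lie in a fixed compact subset of $G$, and put $J=(g^{-1})'$. Then for every probability measure $\nu$ on $X$ and every $t\geq0$,
\[\int_X\big|P_t(g\nu)(x)-J(x)^d\,(P_{t-\log J(x)}\nu)(g^{-1}x)\big|\d x\leq Ce^{-t}.\]
\end{lemma}

{\it Proof.} By \eqref{mob}, $|g^{-1}x-g^{-1}y|/J(x)=|x-y|\exp(O(|x-y|))$. So, up to a factor $1+O(e^{-t})$, the second term is obtained from the first by multiplying $|x-y|$ by $\exp(O(|x-y|))$ in the kernel. For each $y$, this changes the kernel by $O(e^{-t})$ in $L^1(\mathrm{d}x)$. \hfill$\blacksquare$

\subsection{Stationary measures}\label{stat}
Let $\nu$ be $\mu$-stationary and let $g_1,g_2,\dots$ be independent with law $\mu$. Then $g_1\cdots g_m\nu$ is a martingale. Hence $\nu$ is also stationary for the law of $g_1\cdots g_\tau$, for every bounded stopping time $\tau$. We also recall the standard fact that if $\mu$ is not carried by a compact subgroup, then
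\begin{equation}\label{escape}
\frac1m\sum_{l=1}^m\mu^{*l}(\cK)\rightarrow0,\quad\text{for every compact set }\cK\subset G.
\end{equation}

\begin{lemma}\label{smooth}
Let $\mu$ be an absolutely continuous probability measure on $G$ with $\int\|g\|^q\d\mu(g)<\infty$ for all $q>0$. Then every $\mu$-stationary measure $\nu$ on $X$ has a $C^1$ density.
\end{lemma}

{\it Proof.} The norm of $g$ acting on $C^1$ densities is bounded by a constant times a power of the matrix norm $\|g\|$. So we can write $\mu=\mu_1+\mu_2$, where $\mu_1$ has a density in $C_c^\infty(G)$ and the signed measure $\mu_2$ acts with norm less than $1$, both on measures and on $C^1$ densities. Then $\nu=\sum_{l\geq0}\mu_2^{*l}*\mu_1*\nu$, and the series converges in $C^1$. \hfill$\blacksquare$

\section{Main technical result}

In this section, $H$ is a connected Lie group whose Lie algebra $\fh$ satisfies $[\fh,\fh]=\fh$. In particular, $H$ is unimodular. We fix a Euclidean norm on $\fh$ and put $B(r)=\{\exp Y:|Y|\leq r\}$.

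A {\it field} is a continuous map $\Phi$ from $H$ to the unit ball of a separable complex Hilbert space. We say that it is {\it $L$-Lipschitz} if $\|\Phi(z\exp Y)-\Phi(z)\|\leq L|Y|$ for all $z\in H$ and $Y\in\fh$. It suffices to check this for small $Y$. Given a finite positive measure $\Omega$ on $H\times H$, we define the {\it energy} and the {\it mass} of $\Phi$ by
\[\cE_\Omega(\Phi)=\int\|\Phi(z)-\Phi(z')\|^2\d\Omega(z,z'),\qquad \cM_\Omega(\Phi)=\int\|\Phi(z)\|^2\d\Omega(z,z').\]
For $b\in H$, let $\Omega b$ be the image of $\Omega$ under $(z,z')\mapsto(zb,z'b)$.

\begin{theorem}\label{maintech}
Let $\Omega_i$ be positive measures on a compact subset of $H\times H$ which converge weakly to a finite absolutely continuous measure. Let $\Phi_i$ be $e^{n_i}$-Lipschitz fields, where $n_i\to\infty$. Assume that for some constant $C$:
\begin{enumerate}
\item $\|\Omega_ib-\Omega_i\|\leq Cs^{-4}$, for all $i$, all $s\geq1$ and all $b\in B(e^{-s})$;
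\item $\|\int_Hf(z)\Phi_i(z)\d z\|\to0$, for every $f\in C^1_c(H)$;
\item $\cE_{\Omega_i}(\Phi_i)\leq C/n_i$, for all $i$.
\end{enumerate}
Then $\cM_{\Omega_i}(\Phi_i)\to0$.
\end{theorem}

The proof iterates the following lemma, in which the measures $\Omega_i$ play no role.

\begin{lemma}\label{halving}
Let $n$ be large enough in terms of $H$, and let $\Phi$ be an $e^n$-Lipschitz field. Then there are an $e^{n/2+5\sqrt n}$-Lipschitz field $\Psi$ and a probability measure $\kappa$ on $B(2e^{-\sqrt n})$ such that, for all $z,z'\in H$ and $f\in C^1_c(H)$,
\begin{enumerate}[label=(\alph*)]
\item $\|\Psi(z)-\Psi(z')\|^2\leq2\int\|\Phi(zb)-\Phi(z'b)\|^2\d\kappa(b)+n^{-2}$;
\item $\|\Psi(z)\|^2\geq\int\|\Phi(zb)\|^2\d\kappa(b)-n^{-2}$;
\item $\|\int f\Psi\|\leq\|\int f\Phi\|+C_fn^{-2}$, where $C_f$ depends only on $H$ and $f$.
\end{enumerate}
\end{lemma}

{\it Proof.} Let $\cH$ be the target space of $\Phi$. Put $K=e^{\sqrt n}$, $\delta=e^{-n/2}$ and $\mathbf e(y)=e^{2\pi iy}$. Constants depend only on $H$.

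For a vector $a$ in a Hilbert space, let $q(a)=a\otimes\bar a/\|a\|$, with $q(0)=0$. Then $\|q(a)\|=\|a\|$, and $q(a)$ is unchanged when $a$ is multiplied by a scalar of modulus one. Moreover,
\begin{equation}\label{two}
\|q(a)-q(b)\|^2\leq2\|a-b\|^2.
\end{equation}
Indeed, put $p=|\langle a,b\rangle|$ and $s=\|a\|\|b\|$, and assume as we may that $s>0$. The left side equals $\|a\|^2+\|b\|^2-2p^2/s$. So the right side exceeds it by at least $2s-4p+2p^2/s=2(s-p)^2/s$.

We first decompose $\Phi$ into local frequencies. Let $\omega\geq0$ be a dilate of a fixed smooth bump function on $\fh$, supported in $\{|Z|\leq\delta\}$, with $\|\omega\|_2=1$. For $\xi\in\fh^*$, put
\[\widehat\Phi(z,\xi)=\int_\fh\omega(Z)\,\mathbf e(-\xi(Z))\,\Phi(z\exp Z)\d Z.\]
We view $\widehat\Phi(z)$ as an element of $L^2(\fh^*;\cH)$. By Plancherel's theorem, $\|\widehat\Phi(z)\|^2=\int\omega(Z)^2\|\Phi(z\exp Z)\|^2\d Z\leq1$.

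For $|Y|,|Z|\leq\delta$, we have $\exp Y\exp Z\in\exp(Y+Z)B(C\delta|Y|)$ and $\|\omega(\cdot-Y)-\omega\|_2\leq C|Y|/\delta$. Since $e^n\delta=1/\delta$, this gives
\begin{equation}\label{cov}
\big\|\widehat\Phi(z\exp Y,\xi)-\mathbf e(\xi(Y))\widehat\Phi(z,\xi)\big\|_{L^2(\mathrm{d}\xi)}\leq C|Y|/\delta.
\end{equation}
As $\widehat\Phi$ is $Ce^n$-Lipschitz, it follows that $\|(\mathbf e(\xi(Y))-1)\widehat\Phi(z,\xi)\|_{L^2(\mathrm{d}\xi)}\leq Ce^n|Y|$. Averaging the square of this inequality over $|Y|\leq e^{-n}/K$, we get
\begin{equation}\label{tail}
\int_{|\xi|\geq Ke^n}\|\widehat\Phi(z,\xi)\|^2\d\xi\leq CK^{-2}.
\end{equation}

Let $R=K^4/\delta$. Put $D_0=\{|\xi|<R\}$, and $D_j=\{2^{j-1}R\leq|\xi|<2^jR\}$ for integers $1\leq j\leq n$. These sets cover $\{|\xi|<Ke^n\}$. Let $\Theta_0(z)$ be the restriction of $\widehat\Phi(z)$ to $D_0$. By \eqref{cov}, $\Theta_0$ is a $CR$-Lipschitz field.

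For $j\geq1$, put $\rho_j=2^{-j}K^{-2}$, so that $\rho_j|\xi|\asymp K^2/\delta$ on $D_j$. Let $\beta_j$ be the normalized Haar measure on $B(\rho_j)$. For $\xi\in D_j$, define
\[V(z,\xi)=\big(h\mapsto\widehat\Phi(zh,\xi)\big)\in L^2(\beta_j;\cH),\qquad \Theta_j(z,\xi)=q(V(z,\xi)).\]
We view $\Theta_j(z)$ as a square integrable function of $\xi\in D_j$. Its norm is at most $1$.

{\bf Claim 1.} For $j\geq1$, the field $\Theta_j$ is $CK^2/\delta$-Lipschitz.

{\it Proof of Claim 1.} Put $\xi_h=\xi\circ\Ad(h^{-1})$. Let $V_Y(z,\xi)$ be the function $h\mapsto\mathbf e(\xi_h(Y))\widehat\Phi(zh,\xi)$. Applying \eqref{cov} at the point $zh$, we get for $|Y|\leq\delta/2$ that
\begin{equation}\label{covV}
\|V(z\exp Y)-V_Y(z)\|_{L^2(D_j)}\leq C|Y|/\delta.
\end{equation}
Since $|\xi_h-\xi|\leq C\rho_j|\xi|\leq CK^2/\delta$, the function $V_Y(z,\xi)$ is within $CK^2|Y|/\delta$ of $\mathbf e(\xi(Y))V(z,\xi)$ in $L^2(D_j)$. The map $q$ removes the scalar $\mathbf e(\xi(Y))$, so \eqref{two} gives the claim. \hfill$\square$

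The next claim is the place where the bracket structure of $\fh$ is used.

{\bf Claim 2.} Let $j\geq1$. Let $a$ have law $\beta_j$, and let $Y$ be independent of $a$ and uniform in $\{|Y|\leq\delta/K\}$. Then $\|\bE\,\Theta_j(za\exp Y)\|\leq CK^{-1/8}$, for every $z\in H$.

{\it Proof of Claim 2.} We regard $\Theta_j(z,\xi)$ as a function of $(h,h')\in B(\rho_j)^2$ with values in $\cH\otimes\overline\cH$. By \eqref{covV} and \eqref{two}, up to an error of norm $C/K$, averaging over $Y$ multiplies this function by $\bE\,\mathbf e(\xi_h(Y)-\xi_{h'}(Y))$. This multiplier does not depend on $z$ and is bounded by $1$. It is $O(K^{-1/2})$ outside the set
\[\Delta_\xi=\{(h,h'):|\xi_h-\xi_{h'}|\leq K^{3/2}/\delta\}.\]
It therefore suffices to bound $1_{\Delta_\xi}\bE\,\Theta_j(za,\xi)$.

Since $\fh$ is perfect, there are unit vectors $Z_0,Y_0\in\fh$ with $\xi([Z_0,Y_0])\geq c|\xi|$. So, for $|Z|\leq\rho_j$, the derivative of $Z\mapsto\xi_{\exp Z}(Y_0)$ in the direction $Z_0$ has absolute value at least $c|\xi|/2$. By Fubini's theorem,
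\begin{equation}\label{thin}
(\beta_j\times\beta_j)(\Delta_\xi)\leq\frac{CK^{3/2}}{\delta\rho_j|\xi|}\leq CK^{-1/2}.
\end{equation}

Let $m(\xi)^2$ be the average of $\|\widehat\Phi(zb,\xi)\|^2$ over $b\in B(3\rho_j)$. Then $\int m(\xi)^2\d\xi\leq1$, and $\bE\|\widehat\Phi(zah,\xi)\|^2\leq Cm(\xi)^2$ for each $h\in B(\rho_j)$. The values of $a$ with $\|V(za,\xi)\|\leq K^{-1/8}m(\xi)$ contribute to $\bE\,\Theta_j(za,\xi)$ a vector of norm at most $K^{-1/8}m(\xi)$. At each point $(h,h')$, the other values of $a$ contribute at most
\[K^{1/8}m(\xi)^{-1}\,\bE\big(\|\widehat\Phi(zah,\xi)\|\,\|\widehat\Phi(zah',\xi)\|\big)\leq CK^{1/8}m(\xi).\]
By \eqref{thin}, we get $\|1_{\Delta_\xi}\bE\,\Theta_j(za,\xi)\|\leq CK^{-1/8}m(\xi)$. Now square and integrate over $\xi\in D_j$. \hfill$\square$

Let $\Theta=\bigoplus_{0\leq j\leq n}\Theta_j$, and let $\beta$ be the normalized Haar measure on $B(1/K)$. Define $\Psi_0(z)$ to be the function $b\mapsto\Theta(zb)$, with the norm of $L^2(\beta)$. By Claim 1, $\Psi_0$ is $K^5/\delta$-Lipschitz. Let $\kappa$ be the law of $b\exp Z$, where $b$ and $Z$ are independent with laws $\beta$ and $\omega^2\d Z$.

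We have $\|\beta*\beta_j-\beta\|\leq C/K$ for all $j\geq1$. Summing over $j$ and using \eqref{tail}, \eqref{two} and Plancherel's theorem, we obtain
\begin{align*}
\|\Psi_0(z)\|^2&=\int\|\Phi(zb)\|^2\d\kappa(b)+O(n/K),\\
\|\Psi_0(z)-\Psi_0(z')\|^2&\leq2\int\|\Phi(zb)-\Phi(z'b)\|^2\d\kappa(b)+O(n/K).
\end{align*}
So, for a suitable $C$, $\Psi=\Psi_0/(1+Cn/K)$ is a field which satisfies (a) and (b).

Finally, right translation by an element of $B(2/K)$ changes $f$ by at most $C_f/K$ in $L^1(H)$. This has three consequences. First, $\|\int f\Psi_0\|\leq\|\int f\Theta\|+C_fn/K$. Second, $\|\int f\Theta_0\|\leq\|\int f\widehat\Phi\|\leq\|\int f\Phi\|+C_f/K$. Third, by Claim 2, $\|\int f\Theta_j\|\leq C_fK^{-1/8}$ for $j\geq1$. Together these give (c). \hfill$\blacksquare$

\medskip
{\it Proof of Theorem \ref{maintech}.} Fix a large number $n_*$ and an index $i$ with $n_i>n_*$. Write $\cE$ and $\cM$ for the energy and mass with respect to $\Omega_i$. Put $m_0=n_i$ and $m_{l+1}=m_l/2+5\sqrt{m_l}$. Let $J$ be the first index with $m_J\leq n_*$. Then $m_J\geq n_*/2$, and $m_{l+1}\leq2m_l/3$ for $l<J$. Since $n_*$ is large,
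\[2^{J-l}m_J=m_l\prod_{l\leq j<J}(1+10m_j^{-1/2})\leq2m_l,\qquad\text{hence}\qquad 2^{J-l}\leq4m_l/n_*.\]

Starting from $\Phi^0=\Phi_i$, Lemma \ref{halving} produces $e^{m_l}$-Lipschitz fields $\Phi^l$, for $l\leq J$. By assumption (1), applied with $s=\sqrt{m_l}-1$,
\[\cE(\Phi^{l+1})\leq2\cE(\Phi^l)+Cm_l^{-2},\qquad\cM(\Phi^{l+1})\geq\cM(\Phi^l)-Cm_l^{-2}.\]
So the $e^{n_*}$-Lipschitz field $\Psi_i=\Phi^J$ satisfies, by assumption (3),
\begin{equation}\label{bottom}
\cE(\Psi_i)\leq\frac{4n_i}{n_*}\cE(\Phi_i)+\frac C{n_*}\sum_{l<J}\frac1{m_l}\leq\frac C{n_*},\qquad\cM(\Psi_i)\geq\cM(\Phi_i)-\frac C{n_*}.
\end{equation}
By assumption (2), we also have $\limsup_i\|\int f\Psi_i\|\leq C_f/n_*$, for every $f\in C_c^1(H)$.

Let $\Omega=\lim\Omega_i$ and $\eps>0$. Approximate the density of $\Omega$ within $\eps$ in $L^1$ by a finite sum $\sum_jf_j(z)\tilde f_j(z')$, with real $f_j,\tilde f_j\in C^1_c(H)$. For fixed $n_*$, the functions $\langle\Psi_i(z),\Psi_i(z')\rangle$ are bounded by $1$ and equicontinuous. So their integrals against $\Omega_i-\Omega$ tend to $0$, and
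\[\limsup_i\Big|\int\langle\Psi_i(z),\Psi_i(z')\rangle\d\Omega_i\Big|\leq\eps+C_\eps/n_*^2.\]
Since $\cM(\Psi_i)\leq\cE(\Psi_i)+2|\int\langle\Psi_i(z),\Psi_i(z')\rangle\d\Omega_i|$, we deduce from \eqref{bottom} that $\limsup_i\cM_{\Omega_i}(\Phi_i)\leq2\eps+C_\eps/n_*$. We conclude by letting $n_*\to\infty$ and then $\eps\to0$. \hfill$\blacksquare$

\section{Proofs of the main results}

We first prove Theorem \ref{D}, by an induction on scales in which Theorem \ref{maintech} provides the gain. We then derive Theorems \ref{A}, \ref{B} and \ref{C}.

\subsection{Proof of Theorem \ref{D}}
Put $T_N=\frac1N\int_N^{2N}S_s\d s$. The inductive step is the following statement.

\begin{proposition}\label{step}
Let $\mu_i$ and $\nu_i$ be as in Theorem \ref{D}. Let $A\geq1$ and $N_i\to\infty$, and assume that $T_{N_i}\nu_i\in\cR_A$ for all $i$. Then $N_i^4\|T_{2N_i}\nu_i-T_{N_i}\nu_i\|_2\to0$.
\end{proposition}

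{\it Proof.} We drop the index $i$, which is always assumed large. Constants do not depend on $i$, and $o(1)$ refers to $i\to\infty$. Put $F=T_N\nu$ and $n=N/(100d)$. As $\cR_A$ is compact, we may assume that $F$ converges in $L^2(X)$. For every Lipschitz function $f$,
\begin{equation}\label{close}
\Big|\int f\d\nu-\int fF\d x\Big|\leq e^{-N}\Lip(f).
\end{equation}
In particular, for fixed $\rho>0$,
\begin{equation}\label{smallballs}
\text{every ball of radius $\rho$ has $\nu$-measure at most }C\rho^{d/2}+o(1).
\end{equation}

Let $Q$ be a ball of radius $r$. We say that a Lipschitz function $f$ on $X$ is {\it adapted} to $Q$ if it vanishes outside $Q$, if $\|f\|_2\leq r^{d/2}$ and $\|f\|_\infty+r\Lip(f)\leq e^{N/2}$, and if
\[\Big|\int_Q f\varphi\d x\Big|\leq e^{-n}r^d\big(\|\varphi\|_\infty+r\Lip(\varphi)\big),\quad\text{for every Lipschitz function $\varphi$ on $Q$}.\]

{\bf Claim 1.} There is a constant $C_1$ such that $|\int f\d\nu|\leq CN^{-4}\nu(C_1Q)$, whenever $f$ is adapted to a ball $Q$.

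{\it Proof of Claim 1.} By \eqref{smallballs}, we can choose $C_1\geq4$ such that sets of diameter at most $8/(C_1-2)$ have $\nu$-measure at most $1/2$. Let $\Lambda\leq e^{N/2}$ be the least number such that $|\int f\d\nu|\leq\Lambda\nu(C_1Q)$ for all $Q$ and all $f$ adapted to $Q$.

Fix a small constant $\rho>0$, and let $f$ be adapted to a ball $Q$ of radius $r$. Combining \eqref{close} with \eqref{reg} for $s=n$, we get
\begin{equation}\label{bigballs}
\Big|\int f\d\nu\Big|\leq CN^{-4},\quad\text{if }r\geq\rho.
\end{equation}
If $r\geq1/2$, then $C_1Q=X$ and this is the required bound. So assume that $r<1/2$.

Let $\gamma_m=g_1\cdots g_m$ be the random walk of Section \ref{stat}, and put $p_m=\gamma_m(0)$. Let $\tau$ be the first time at which $|p_\tau-x_Q|\leq2r$. On the event $\tau<\infty$, we have $1-|p_\tau|^2\leq4r$. So by \eqref{mob}, for $x,y\notin C_1Q$,
\[|\gamma_\tau^{-1}x-\gamma_\tau^{-1}y|=\frac{(1-|p_\tau|^2)|x-y|}{|p_\tau-x||p_\tau-y|}\leq\frac8{C_1-2}.\]
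Hence $\gamma_\tau\nu(C_1Q)\geq1/2$, and optional stopping gives $\bP(\tau<\infty)\leq2\nu(C_1Q)$.

On the event $\tau>m$, the set $\gamma_m^{-1}Q$ has diameter at most $2(1-|p_m|^2)/r$. By \eqref{escape}, $|p_m|\to1$ in probability along a subsequence. Since $\nu$ has no atoms, we may stop at time $\min(\tau,m)$ and pass to the limit, to get
\begin{equation}\label{stopped}
\int f\d\nu=\bE\Big(1_{\tau<\infty}\int f\circ\gamma_\tau\d\nu\Big).
\end{equation}

The hyperbolic distance from $p_{\tau-1}$ to $p_\tau$ is bounded, and $|p_{\tau-1}-x|\geq r$ on $Q$. So $|p_\tau-x|\asymp r$ on $Q$. Put $r'=(1-|p_\tau|)/r\leq2$. By \eqref{mob}, on $Q$ the derivative $(\gamma_\tau^{-1})'$ is comparable to $r'/r$, and its logarithm is $C/r$-Lipschitz. By a change of variables, $c\,f\circ\gamma_\tau$ is adapted to a ball $Q'$ of radius comparable to $r'$. Here $c$ does not depend on $\rho$.

If the radius of $Q'$ is at least $\rho$, we apply \eqref{bigballs}. Otherwise, we use the definition of $\Lambda$ together with \eqref{smallballs}. In this way \eqref{stopped} yields
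\[\Lambda\leq CN^{-4}+C'\big(\rho^{d/2}+o(1)\big)\Lambda,\]
with $C'$ independent of $\rho$. If $\rho$ is small enough, then $\Lambda\leq CN^{-4}$. \hfill$\square$

For $(x,t)\in X\times\R$, define
\[w(x,t)=W_t\nu(x),\qquad u(x,t)=(S_{t+2n}-S_{t+n})\nu(x),\qquad k=u/w.\]
Comparing the kernels, we see that for $t\geq0$,
\begin{equation}\label{crude}
|k|+|\partial_tk|\leq Ce^{2dn},\qquad|\nabla_xk|\leq Ce^{t+(2d+2)n}.
\end{equation}
Moreover, $w(x,t)$ changes by a bounded factor when $x$ moves by $O(e^{-t})$ and $t$ moves by $O(1)$. We call this the {\it Harnack property}. Note also that $\nu(Q)\leq Ce^{-dt}w(x,t)$, if $Q$ contains $x$ and has radius $O(e^{-t})$.

{\bf Claim 2.} Let $t\in[n,6N]$ and let $Q$ be a ball of radius $r=e^{-t}$. Then $\int_Qk(x,t)^2\d x\leq CN^{-8}r^d$.

{\it Proof of Claim 2.} Let $f_0\in L^2(Q)$ have norm one, and put $f=r^{d/2}(S_{t+2n}-S_{t+n})f_0$. Then $\|f\|_2\leq2r^{d/2}$ and $\|f\|_\infty+r\Lip(f)\leq Ce^{(d+2)n}$. If $\varphi$ is Lipschitz on $2Q$, then $|(S_{t+2n}-S_{t+n})\varphi|\leq2e^{-n}r\Lip(\varphi)$ on $Q$. So $cf$ is adapted to $2Q$. By Claim 1 and duality, $\|u(\cdot,t)\|_{L^2(Q)}\leq CN^{-4}r^{-d/2}\nu(2C_1Q)\leq CN^{-4}r^{d/2}\inf_Qw(\cdot,t)$. \hfill$\square$

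{\bf Claim 3.} For every constant $C_0$ there is $C$ such that, for $t\in[N/2,5N]$,
\[\Big\|\sup_{|t'-t|\leq C_0}|w(\cdot,t')-F|\Big\|_2\leq CN^{-4}.\]

{\it Proof of Claim 3.} We first show that
\begin{equation}\label{Ss}
\|S_s\nu-F\|_2\leq CN^{-4},\quad\text{for }s\in[2n,6N].
\end{equation}
For $s\in[2n,3n]$, this follows from \eqref{close} and \eqref{reg}. By the regularity of the kernel of $W_t$,
\begin{equation}\label{WS}
|w(\cdot,t')-W_{t'}S_{t+n}\nu|\leq Ce^{-n}w(\cdot,t),\quad\text{for }t\geq n\text{ and }|t'-t|\leq C_0.
\end{equation}
So if \eqref{Ss} holds for $s=t+n$, then $\|w(\cdot,t)\|_2\leq C$. Claim 2 and the Harnack property then give $\|u(\cdot,t)\|_2\leq CN^{-4}$, which implies \eqref{Ss} for $s=t+2n$. After at most $600d$ such steps, \eqref{Ss} is proved.

Now take $F_1$ from \eqref{reg} with $s=n$, and write $S_{t+n}\nu=F_1+F_3$. Then $\|F_3\|_2\leq CN^{-4}$. We have $|W_{t'}F_3|\leq CW_t|F_3|$ and $|W_{t'}F_1-F_1|\leq Ce^{n/2-t}$. With \eqref{WS}, this gives the claim. \hfill$\square$

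We let $G$ act on $X\times\R$ by $g(x,t)=(gx,\,t-\log g'(x))$. We write $y=(x,t)$ and $\mathrm{d}y=\mathrm{d}x\d t$. The next claim expresses the orthogonality of martingale increments. The point is that the bound does not grow with the length of the range of $t$.

{\bf Claim 4.} $\displaystyle\int_{X\times[N/2,5N]}\int_G|k(gy)-k(y)|^2\d\mu(g)\,w(y)\d y\leq CN^{-8}$.

{\it Proof of Claim 4.} We identify $w$ and $u$ with the measures $w\d y$ and $u\d y$. Let $C_0$ bound $|\log g'|$ for $g$ in the support of $\mu$. Let $\theta$ be the indicator function of $X\times[N/2-C_0,5N+C_0]$, and put $P\theta(y)=\int\theta(gy)\d\mu(g)$. The integral in the claim is at most
\[\iint\theta(gy)|k(gy)-k(y)|^2w(y)\d\mu(g)\d y=\int\theta k^2\,(\mu*w)-2\int\theta k\,(\mu*u)+\int(P\theta)k^2w.\]
By Lemma \ref{covariance} and stationarity, $\mu*w-w$ and $\mu*u-u$ have total variation $O(e^{-N/2})$ on the support of $\theta$. By \eqref{crude}, the right side is therefore $\int(P\theta-\theta)k^2w+O(e^{-N/4})$. The function $P\theta-\theta$ vanishes unless $t$ is within $2C_0$ of $N/2$ or of $5N$. For each such $t$, Claim 2 and the Harnack property give $\int_Xk^2w\d x\leq CN^{-8}$. \hfill$\square$

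Let $I=[0.9N,4N]$ and $I'=[0.8N,4.1N]$. Claim 2 gives $\int_{X\times I}k^2w\leq CN^{-7}$. We now improve on this.

{\bf Claim 5.} $\int_{X\times I}k^2w\d y=o(N^{-7})$.

{\it Proof of Claim 5.} Let $H$ and $\pi=\pi_i$ be given by admissibility, and let $\cK$ be a compact set carrying all the $\mu_i$. Fix a point $x_0$ whose $H$-orbit omits at most one point, and put $y_t=(x_0,t)$.

Let $\eps>0$. Choose a compact set $X'\subset Hx_0$ such that, for each $g\in\cK$, the complement of $g^{-1}X'$ lies in a ball of radius $\eps$. By Claim 2, the Harnack property and the bound $\|w(\cdot,t)\|_2\leq C$,
\begin{equation}\label{cusp}
\int_{(X\setminus g^{-1}X')\times I}k^2w\d y\leq C_2\,\eps^{d/2}N^{-7},
\end{equation}
where $C_2$ does not depend on $\eps$. All other constants below may depend on $\eps$.

Choose a relatively compact open set $Z\subset H$ with $X'\subset Zx_0$. Choose $\chi,\chi_1\in C_c^\infty(H)$ with values in $[0,1]$, such that $\chi=1$ near $\overline Z$, and $\chi_1=1$ on $h\cdot\operatorname{supp}\chi$ for all $h\in H\cap\cK\cK^{-1}$. The map $z\mapsto zx_0$ is a submersion. So it sends the Haar measure of a compact set to a measure at most $C\d x$, and the Haar measure of $Z$ to a measure which is at least $c\d x$ on $X'$.

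Define a measure $\Omega$ on $H\times H$ by
\[\int\varphi\d\Omega=\int_{G\times H}\int_H\varphi(z,hz)\,\chi(z)F(g^{-1}zx_0)\d z\d\pi(g,h).\]
As $i\to\infty$, it converges weakly to the measure given by the same formula with the limits of $F$ and $\pi$. This limit is absolutely continuous, by condition (iii) of admissibility and Fubini's theorem. Moreover, \eqref{reg} gives assumption (1) of Theorem \ref{maintech}: under translation by $b\in B(e^{-s})$, the part coming from $F_1$ changes by at most $Ce^{-s/2}$, and the part coming from $F_2$ has norm at most $Cs^{-4}$.

Next, we define the fields. For $t\in I'$, let $\kappa_t$ be the probability measure on $B(e^{-t})$ obtained by dilating a fixed smooth bump function in exponential coordinates. Put
\[\Phi_t(z)=c_0N^4\chi_1(z)\,\big(b\mapsto k(zby_t)\big)\in L^2(\kappa_t),\]
where $c_0>0$ is a small constant. Let $z$ lie in a fixed compact set and write $zy_t=(x',t')$, so that $|t'-t|\leq C$. The image of $\kappa_t$ under $b\mapsto zbx_0$ has a density $\alpha$ which is supported within $Ce^{-t}$ of $x'$, with $\alpha\leq Ce^{dt}$ and $\Lip(\alpha)\leq Ce^{(d+1)t}$. By \eqref{crude}, $k(zby_t)=k(zbx_0,t')+O(e^{2dn-t})$. So Claim 2 shows that $\|\Phi_t\|\leq1$ if $c_0$ is small. By \eqref{crude} again, $\Phi_t$ is $e^{6N}$-Lipschitz.

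Put $\varphi=\alpha/w(\cdot,t')$. Then $\Lip(\varphi)\leq Ce^{(d+1)t}/w(x',t')$. Also, $(S_{t'+2n}-S_{t'+n})\varphi$ is supported in a ball of $\nu$-measure at most $Ce^{-dt}w(x',t')$. Therefore
\[\Big|\int k(x,t')\alpha(x)\d x\Big|=\Big|\int(S_{t'+2n}-S_{t'+n})\varphi\d\nu\Big|\leq Ce^{-n},\]
and so $|\int k(zby_t)\d\kappa_t(b)|\leq Ce^{-n}$. For $f\in C_c^1(H)$, the integral $\int f(z)\chi_1(z)k(zby_t)\d z$ varies by at most $C_fe^{2dn-t}$ as $b$ ranges over $B(e^{-t})$. We conclude that $\|\int f\Phi_t\|\leq C_fN^4e^{-n}$. This is assumption (2), uniformly in $t\in I'$.

We now estimate the energy and the mass of $\Phi_t$. By Claim 3, replacing $F(g^{-1}zx_0)$ by $w(g^{-1}zy_t)$ changes $\Omega$ by at most $CN^{-4}$. By the Harnack property, $w(g^{-1}zy_t)\asymp w(g^{-1}zby_t)$ for $b\in B(e^{-t})$. Taking $zb$ as the new variable, we get, for a fixed compact set $Z'\subset H$,
\begin{align}
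\cE_\Omega(\Phi_t)&\leq CN^8\int\!\!\int_{Z'}|k(zy_t)-k(hzy_t)|^2\,w(g^{-1}zy_t)\d z\d\pi(g,h)+CN^{-4},\label{En}\\
\cM_\Omega(\Phi_t)&\geq cN^8\int\!\!\int_Zk(zy_t)^2\,w(g^{-1}zy_t)\d z\d\pi(g,h)-CN^{-4}.\label{Ma}
\end{align}
Put $y=g^{-1}zy_t$. The map $(z,t)\mapsto y$ sends $\mathrm{d}z\d t$ on $Z'\times I'$ to a measure at most $C\d y$, carried by $X\times[N/2,5N]$. It sends $\mathrm{d}z\d t$ on $Z\times I'$ to a measure which is at least $c\d y$ on $g^{-1}X'\times I$. Moreover,
\[|k(zy_t)-k(hzy_t)|^2\leq2|k(gy)-k(y)|^2+2|k(hgy)-k(y)|^2.\]
So \eqref{En}, condition (ii) of admissibility and Claim 4 give $\int_{I'}\cE_\Omega(\Phi_t)\d t\leq C$.

Thus, for every $\eta>0$, we have $\cE_\Omega(\Phi_t)\leq1/(\eta N)$ outside a subset of $I'$ of measure at most $C\eta N$. Theorem \ref{maintech} applies to any sequence $t_i$ of such parameters, so $\cM_\Omega(\Phi_t)\to0$ uniformly over them. Since the mass is bounded and $\eta$ is arbitrary, $\int_{I'}\cM_\Omega(\Phi_t)\d t=o(N)$. By \eqref{Ma},
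\[\int\!\!\int_{g^{-1}X'\times I}k(gy)^2w(y)\d y\d\pi(g,h)=o(N^{-7}).\]
By Claim 4, we may replace $k(gy)$ by $k(y)$ here. The total mass of $\pi$ is bounded below. So, adding \eqref{cusp}, we get $\int_{X\times I}k^2w\leq(C_2\eps^{d/2}+o(1))N^{-7}$. As $\eps$ is arbitrary, the claim follows. \hfill$\square$

We can now finish the proof of the proposition. For $M>0$ and $t\in I$, Claim 2 and the Harnack property give
\[\|u(\cdot,t)\|_2^2=\int_Xk^2w^2\d x\leq M\int_Xk^2w\d x+CN^{-8}\int_{\{w(\cdot,t)>cM\}}w^2\d x.\]
By Claim 3 and the compactness of $\cR_A$, the last integral is arbitrarily small when $M$ and $i$ are large, uniformly in $t\in I$. So Claim 5 gives $\int_I\|u(\cdot,t)\|_2^2\d t=o(N^{-7})$. Finally,
\[T_{2N}-T_N=\frac1{2N}\int_N^{2N}\big((S_{s+N}-S_s)+(S_{s+2N}-S_s)\big)\d s.\]
Telescoping in steps of length $n$, we get $\|T_{2N}\nu-T_N\nu\|_2\leq\frac CN\int_I\|u(\cdot,t)\|_2\d t=o(N^{-4})$. \hfill$\blacksquare$

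\medskip
{\it Proof of Theorem \ref{D}.} Let $F_\infty$ be the density of $\lim\nu_i$, and put $A_0=\|F_\infty\|_\infty+\Lip(F_\infty)+1$. Let $N_0\geq1$, and call {\it scales} the numbers $2^jN_0$, $j\geq0$. Consider a probability measure $\nu$ and a scale $N$ such that
\begin{equation}\label{ind}
\begin{gathered}
\|T_{N_0}\nu\|_\infty+\Lip(T_{N_0}\nu)\leq A_0,\\
\|T_{2M}\nu-T_M\nu\|_2\leq M^{-4}\quad\text{for all scales }M<N.
\end{gathered}
\end{equation}
We claim that $T_N\nu\in\cR_A$, where $A$ depends only on $A_0$ and $d$. Indeed, given $s\geq1$, let $M$ be the largest scale with $M\leq\min(N,s/(4d+4))$, or $M=N_0$ if there is none. Put $F_1=T_M\nu$. Then $\|F_1\|_\infty+\Lip(F_1)$ is at most $A_0$ if $M=N_0$, and at most $Ce^{2(d+1)M}\leq Ce^{s/2}$ otherwise. Moreover, either $M=N$, or $M\geq s/(8d+8)$ and $\|T_N\nu-F_1\|_2\leq2M^{-4}$. This proves the claim.

Fix this $A$. Proposition \ref{step} applies to every subsequence of $(\mu_i,\nu_i)$. So there are $i_0$ and $N_0$ such that, for all $i\geq i_0$ and $N\geq N_0$,
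\[T_N\nu_i\in\cR_A\quad\Longrightarrow\quad\|T_{2N}\nu_i-T_N\nu_i\|_2\leq N^{-4}.\]
As $i\to\infty$, $T_{N_0}\nu_i$ converges to $T_{N_0}F_\infty$ in $C^1$. The Markov operator $T_{N_0}$ commutes with rotations, so it increases neither the supremum norm nor the Lipschitz constant. Hence the first line of \eqref{ind} holds for $\nu=\nu_i$, for all large $i$. By induction, \eqref{ind} then holds at all scales $N$. So $T_N\nu_i$ converges in $L^2$ along the scales to an element of $\cR_A$, which is the density of $\nu_i$. \hfill$\blacksquare$

\subsection{Deducing Theorem \ref{A}}
Assume that the theorem fails. Then there is a sequence of systems with the given $U_j$ and $p_j$, and with $\eps:=\sum_jp_j\log(1/r_j)\to0$, whose self-similar measures $\nu_i$ have no $L^2$ density. These measures are non-atomic. Indeed, the atoms of maximal mass would form a finite set invariant under the contractions, that is, a common fixed point.

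Since $1-\sum_jp_jr_jU_j$ is invertible, we can conjugate by a translation so that $\sum_jp_jv_j=0$. As the $v_j$ do not all vanish, we can then conjugate by a dilation so that $\sum_jp_j|v_j|^2=\eps$. In particular, $|v_j|\leq C\sqrt\eps$ and $\log(1/r_j)\leq C\eps$.

Write the random walk as $g_1\cdots g_l(x)=\rho_lO_lx+b_l$, with $O_l\in\SO(d)$. Then $b_l$ is a martingale with increments $O(\sqrt\eps)$. The conditional covariance of $b_{l+1}-b_l$ is $\rho_l^2O_l\Sigma O_l^{-1}$, where $\Sigma=\sum_jp_jv_jv_j^T$ has trace $\eps$. We have $\rho_{\lfloor t/\eps\rfloor}\to e^{-t}$ in probability, locally uniformly in $t$. The law of the walk $(O_l)$ does not depend on $i$, and its paths almost surely equidistribute in $\SO(d)$.

By the martingale central limit theorem, the process $b_{\lfloor t/\eps\rfloor}$ converges in law to $d^{-1/2}\int_0^te^{-s}\d B_s$, where $B$ is a standard Brownian motion in $\R^d$. Since $\nu_i$ is the law of $b_\infty$ and $\bE|b_\infty-b_l|^2\leq Ce^{-\eps l}$, the measures $\nu_i$ converge to a non-degenerate Gaussian measure. Viewed on $\bS^d$, this measure has a smooth density.

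Let $m=\lfloor1/\eps\rfloor$. As $\SO(d)$ has no non-trivial abelian quotient, the It\^o--Kawada theorem shows that the law of $O_L$ tends to the Haar measure as $L\to\infty$. For fixed $L$, the last $L$ of the first $m$ steps move $b_l$ only by $o(1)$. So in the limit, $O_m$ is Haar distributed and independent of the path $(b_l)_{l\leq m}$. In particular, the law of $g_1\cdots g_m$ converges to the law $\sigma$ of $x\mapsto e^{-1}Ux+v$, where $U$ is Haar distributed and $v$ is an independent non-degenerate Gaussian vector.

Let $\tau$ be the smaller of $m$ and the first time at which $|b_l|\geq D$, for a large constant $D$. The laws $\sigma_i$ of $g_1\cdots g_\tau$ are carried by a fixed compact set. Let $\sigma_i'$ be the law of $g_1\cdots g_m$ weighted by $\varphi(\max_{l\leq m}|b_l|)$, where $0\leq\varphi\leq1$ is continuous, equals $1$ on $[0,D-1]$ and vanishes on $[D,\infty)$. Then $\sigma_i'\leq\sigma_i$, and $\sigma_i'$ converges to a non-zero measure $\sigma'\leq\sigma$.

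Put $\mu_i=\sigma_i*\sigma_i$. Then $\nu_i$ is $\mu_i$-stationary. The support of $\mu_i$ consists of strict contractions, so it lies in no compact subgroup. We claim that $(\mu_i)$ is admissible, with $H=\Isom(\R^d)$. Condition (i) holds because $d\geq3$. Let $\pi_i$ be the image of $\sigma_i'\times\sigma_i'$ under
\[(\gamma,\gamma')\mapsto(g,h)=\big(\gamma\gamma',\ \gamma'\gamma(\gamma\gamma')^{-1}\big).\]
Then $h\in H$ and $hg=\gamma'\gamma$, so (ii) holds.

For (iii), it suffices to show that $h$ has an absolutely continuous law under $\sigma\times\sigma$. Write $\gamma x=e^{-1}Ux+v$ and $\gamma'x=e^{-1}U'x+v'$. The rotation part of $h$ is $O=U'UU'^{-1}U^{-1}$. Its law is absolutely continuous, since the commutator map of $\SO(d)$ is analytic and onto, hence a submersion almost everywhere. The translation part of $h$ is
\[(1-e^{-1}OU)v'+(e^{-1}U'-O)v.\]
Conditionally on $U$, $U'$ and $v$, this is a non-degenerate Gaussian vector. This proves (iii).

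By Theorem \ref{D}, for large $i$ the measure $\nu_i$ has a density in $L^2(\bS^d)$, and hence in $L^2(\R^d)$. This is a contradiction. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{B}}
We record two consequences of Theorem \ref{D}. In both, the $\mu_i$ are probability measures on a fixed compact subset of $G$, and $\nu_i$ is a $\mu_i$-stationary measure on $X$.

\begin{lemma}\label{nonsing}
Assume that $\mu_i$ converges weakly to a measure $\mu$ which is not singular, and that $\nu_i$ converges weakly to a measure with Lipschitz density. Then there is $A$ such that $\nu_i$ has a density in $\cR_A$ for all large $i$.
\end{lemma}

{\it Proof.} The support of $\mu$ preserves no set of one or two points of the closed unit ball, since the stabilizer of such a set is Haar null. By compactness, the same holds for $\mu_i$ when $i$ is large. So $\mu_i$ is not carried by a compact subgroup. As a group preserving a finite subset of $X$ with at least three points is relatively compact, the support of $\mu_i$ preserves no non-empty finite subset of $X$. Considering the atoms of maximal mass, we see that $\nu_i$ is non-atomic.

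Let $\mu'\neq0$ be the absolutely continuous part of $\mu$. Approximating $\mathrm{d}\mu'/\mathrm{d}\mu$ by continuous functions with values in $[0,1]$, we find positive measures $\mu_i'\leq\mu_i$ which converge weakly to $\mu'$. Let $\pi_i$ be the image of $\mu_i'\times\mu_i'$ under $(g,\tilde g)\mapsto(g,\tilde gg^{-1})$. This shows that $(\mu_i)$ is admissible with $H=G$, so Theorem \ref{D} applies. \hfill$\blacksquare$

\begin{lemma}\label{diffusion}
Let $m_i\geq1$ be integers, let $R_i\in\SO(d+1)<G$, and let $g_1,g_2,\dots$ be independent with law $\mu_i$. Assume that the processes
\[t\mapsto g_1\cdots g_{\lfloor tm_i\rfloor}R_i^{-\lfloor tm_i\rfloor},\qquad t\in[0,1],\]
converge in law to a continuous process $(M_t)$. Assume also that the law of $M_1$ is absolutely continuous and has all moments. Then, along a subsequence, the $\nu_i$ have densities in a fixed set $\cR_A$.
\end{lemma}

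{\it Proof.} We may assume that $R_i^{m_i}\to R$ and $\nu_i\to\nu$. Then $\nu$ is stationary for the law of $M_1R$. So it has a $C^1$ density, by Lemma \ref{smooth}.

Let $\tau$ be the smaller of $m_i$ and the first time at which $g_1\cdots g_l$ moves the origin by a hyperbolic distance at least $D$. The laws $\sigma_i$ of $g_1\cdots g_\tau$ are carried by a fixed compact set, and $\nu_i$ is $\sigma_i$-stationary. Any weak limit of the $\sigma_i$ dominates the law of $M_1R$ restricted to the event that the path $M_t(0)$ stays within distance $D-1$ of the origin. So it is not singular if $D$ is large, and we can apply Lemma \ref{nonsing} to a subsequence of $(\sigma_i)$. \hfill$\blacksquare$

\medskip
{\it Proof of Theorem \ref{B}.} If (1) fails, then there are measures $\mu_i\to\mu_0$ on $\cK$ with stationary measures $\nu_i$ that have no $L^2$ density. A subsequence of $(\nu_i)$ converges to a $\mu_0$-stationary measure. By Lemma \ref{smooth}, this contradicts Lemma \ref{nonsing}.

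If (2) fails along a sequence $\eps_i\to0$, take $m_i=\lfloor\eps_i^{-2}\rfloor$ and $R_i=1$. By the invariance principle on Lie groups \cite{SV73}, the rescaled walks converge to the diffusion with generator $\frac1{2k}\sum_jY_j^2$. Its law at time $1$ is absolutely continuous by H\"ormander's theorem \cite{Ho67}. It has all moments, since the diffusion solves a linear stochastic differential equation. This contradicts Lemma \ref{diffusion}. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{C}}
After slightly enlarging $I$, it suffices to work in its interior, and we may assume that $\bE v_0=0$. We take $d=1$ and identify $X$ with $\R\cup\{\infty\}$. Let $\mu_{\lambda,E}$ be the law of the M\"obius map
\[x\mapsto\frac1{\lambda v_0-E-x}.\]
The group generated by its support contains a non-trivial translation and an element which moves $\infty$. So it is unbounded and has no finite orbit. By Furstenberg's theorem (see \cite{BL85}), there is a unique $\mu_{\lambda,E}$-stationary measure $\nu_{\lambda,E}$ on $X$. By uniqueness, it depends weakly continuously on $E$.

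{\bf Claim.} There are $\lambda_0>0$ and $A\geq1$ such that $\nu_{\lambda,E}$ has a density in $\cR_A$, for all $0<\lambda<\lambda_0$ and $E\in I$.

{\it Proof of the claim.} Otherwise, there are $\lambda_i\to0$ and $E_i\in I$ such that $\nu_{\lambda_i,E_i}$ has no density in $\cR_i$. We may assume that $E_i=2\cos\theta_i$, where $\theta_i$ converges in $(0,\pi)$.

The random map is the translation by $-\lambda v_0$, followed by the elliptic map $x\mapsto-1/(E+x)$. Conjugate by the affine map which sends the fixed point of the latter in the upper half-plane to $\sqrt{-1}$. These conjugating maps stay in a compact set, so they only change $A$ by a bounded factor. The random map becomes $R_\theta(1+\lambda av_0\mathsf N)$, where $R_\theta$ is a rotation matrix of angle $\theta$, $\mathsf N\neq0$ is a fixed nilpotent matrix, and $|a|=1/\sin\theta$. Thus
\[g_1\cdots g_lR_\theta^{-l}=\prod_{j=1}^l\big(1+\lambda av_j(\mathsf Z+\mathsf Y_{j\theta})\big).\]
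Here $\mathsf Z$ and $\mathsf Y$ are the antisymmetric and symmetric parts of $\mathsf N$, and $\mathsf Y_\alpha=R_\alpha\mathsf YR_\alpha^{-1}$. The matrices $\mathsf Z$ and $\mathsf Y$ generate $\mathfrak{sl}_2(\R)$. The matrix $\mathsf Y_\alpha$ is obtained by turning $\mathsf Y$ through the angle $2\alpha$ in the plane of traceless symmetric matrices.

Consider the martingales $\lambda a\sum_{j\leq t/\lambda^2}v_j(\mathsf Z+\mathsf Y_{j\theta})$. In their covariance, the mixed terms $\mathsf Z\otimes\mathsf Y_{j\theta}$ average to zero, because $\theta_i$ stays away from $0$ and $\pi$. After passing to a subsequence, there are two cases.
\begin{itemize}
\item If $|\theta_i-\pi/2|/\lambda_i^2\to\infty$, then $\mathsf Y_{j\theta}\otimes\mathsf Y_{j\theta}$ averages to a non-zero rotation invariant tensor.
\item If $(\theta_i-\pi/2)/\lambda_i^2\to\zeta\in\R$, then $\mathsf Y_{j\theta}\otimes\mathsf Y_{j\theta}\to\mathsf Y_{\zeta t}\otimes\mathsf Y_{\zeta t}$ as $j\lambda^2\to t$.
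\end{itemize}
In both cases the martingales converge in law to a continuous Gaussian process $\mathsf B$ with independent increments. By \cite{KP91}, the products converge in law to the solution of the It\^o equation $\mathrm{d}M=M\d\mathsf B$, $M_0=1$, which has all moments.

In the first case, $M_t$ is an elliptic left-invariant diffusion. In the second, $M_tR_{\zeta t}$ is a left-invariant diffusion with independent noises in the directions $\mathsf Z$ and $\mathsf Y$. By H\"ormander's theorem, $M_1$ has an absolutely continuous law in both cases. This contradicts Lemma \ref{diffusion}. \hfill$\square$

Fix $0<\lambda<\lambda_0$, and let $\rho_E$ be the density of $\nu_{\lambda,E}$ on $\R$. Passing from densities on the circle to densities on the line is a bounded map between the $L^2$ spaces. So the claim, the compactness of $\cR_A$ and weak continuity show that $E\mapsto\rho_E$ is continuous from $I$ to $L^2(\R)$. Hence $(E,x)\mapsto(\rho_E*\rho_E)(x)$ is bounded and continuous on $I\times\R$.

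Let $\varsigma$ be the random spectral measure of $\delta_0$, and let $m(z)=\int(x-z)^{-1}\d\varsigma(x)$. Then
\[m(z)=\frac1{\lambda v_0-z-m_+(z)-m_-(z)},\]
where $m_\pm$ are the Weyl functions of the two half-line operators. The variables $v_0$, $m_+$ and $m_-$ are independent. For almost every $E$, the boundary values $m_\pm(E)$ exist almost surely. By the continued fraction recursion, their laws are $\mu_{\lambda,E}$-stationary measures on the closed upper half-plane. By \eqref{escape}, these laws give no mass to the open half-plane, so they equal $\nu_{\lambda,E}$. In particular, almost surely $m(E)$ is real for almost every $E$, that is, $\varsigma$ is singular.

For a singular probability measure $\varsigma$, the measures $\frac s2\,1_{\{|m(E)|>s\}}\d E$ have total mass one by Boole's identity, and they converge weakly to $\varsigma$ as $s\to\infty$ \cite{Po96}. So if $f$ is continuous and supported in $I$, dominated convergence gives
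\begin{align*}
\bE\int f\d\varsigma&=\lim_{s\to\infty}\int f(E)\,\frac s2\,\bP\big(|\lambda v_0-E-m_+(E)-m_-(E)|<1/s\big)\d E\\
&=\int f(E)\,\bE\big[(\rho_E*\rho_E)(\lambda v_0-E)\big]\d E.
\end{align*}
Thus the expected spectral measure has a continuous density in the interior of $I$, which proves the theorem. \hfill$\blacksquare$

\begin{thebibliography}{BISG17}

\bibitem[BPS12]{BPS12} B. B\'ar\'any, M. Pollicott and K. Simon, {\it Stationary measures for projective transformations: the Blackwell and Furstenberg measures}, J. Stat. Phys. {\bf 148} (2012).

\bibitem[BQ18]{BQ18} Y. Benoist and J.-F. Quint, {\it On the regularity of stationary measures}, Israel J. Math. {\bf 226} (2018).

\bibitem[BdS16]{BdS16} Y. Benoist and N. de Saxc\'e, {\it A spectral gap theorem in simple Lie groups}, Invent. Math. {\bf 205} (2016).

\bibitem[BL85]{BL85} P. Bougerol and J. Lacroix, {\it Products of random matrices with applications to Schr\"odinger operators}, Birkh\"auser, 1985.

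\bibitem[Bo12a]{Bo12a} J. Bourgain, {\it Finitely supported measures on $SL_2(\R)$ which are absolutely continuous at infinity}, in Geometric aspects of functional analysis, Lecture Notes in Math. {\bf 2050}, Springer, 2012.

\bibitem[Bo12b]{Bo12b} J. Bourgain, {\it On the Furstenberg measure and density of states for the Anderson--Bernoulli model at small disorder}, J. Anal. Math. {\bf 117} (2012).

\bibitem[Bo14]{Bo14} J. Bourgain, {\it An application of group expansion to the Anderson--Bernoulli model}, Geom. Funct. Anal. {\bf 24} (2014).

\bibitem[BG08]{BG08} J. Bourgain and A. Gamburd, {\it On the spectral gap for finitely-generated subgroups of $SU(2)$}, Invent. Math. {\bf 171} (2008).

\bibitem[BI20]{BI20} R. Boutonnet and A. Ioana, {\it Local spectral gap in the group of Euclidean isometries}, Int. Math. Res. Not. IMRN (2020), no. 2, 466--486.

\bibitem[BISG17]{BISG17} R. Boutonnet, A. Ioana and A. Salehi Golsefidy, {\it Local spectral gap in simple Lie groups and applications}, Invent. Math. {\bf 208} (2017).

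\bibitem[CKM87]{CKM87} R. Carmona, A. Klein and F. Martinelli, {\it Anderson localization for Bernoulli and other singular potentials}, Comm. Math. Phys. {\bf 108} (1987).

\bibitem[Do02]{Do02} D. Dolgopyat, {\it On mixing properties of compact group extensions of hyperbolic systems}, Israel J. Math. {\bf 130} (2002).

\bibitem[GJS99]{GJS99} A. Gamburd, D. Jakobson and P. Sarnak, {\it Spectra of elements in the group ring of $SU(2)$}, J. Eur. Math. Soc. {\bf 1} (1999), 51--85.

\bibitem[HV17]{HV17} E. Hart and B. Vir\'ag, {\it H\"older continuity of the integrated density of states in the one-dimensional Anderson model}, Comm. Math. Phys. {\bf 355} (2017).

\bibitem[H\"o67]{Ho67} L. H\"ormander, {\it Hypoelliptic second order differential equations}, Acta Math. {\bf 119} (1967).

\bibitem[Ki23]{Ki23} S. Kittle, {\it Absolutely continuous Furstenberg measures}, preprint, 2023.

\bibitem[KK24]{KK24} S. Kittle and C. Kogler, {\it On absolute continuity of inhomogeneous and contracting on average self-similar measures}, preprint, 2024.

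\bibitem[Ko22]{Ko22} C. Kogler, {\it Local limit theorem for random walks on symmetric spaces}, preprint, 2022.

\bibitem[KP91]{KP91} T. Kurtz and P. Protter, {\it Weak limit theorems for stochastic integrals and stochastic differential equations}, Ann. Probab. {\bf 19} (1991).

\bibitem[LV16]{LV16} E. Lindenstrauss and P. Varj\'u, {\it Random walks in the group of Euclidean isometries and self-similar measures}, Duke Math. J. {\bf 165} (2016).

\bibitem[PS26]{PS26} O. Pikhurko and K. Sakamoto, {\it A zero-one law for the spectral gap property of pairs in $SU(2)$}, preprint arXiv:2603.17869.

\bibitem[Po96]{Po96} A. Poltoratski, {\it On the distributions of boundary values of Cauchy integrals}, Proc. Amer. Math. Soc. {\bf 124} (1996).

\bibitem[SV73]{SV73} D. Stroock and S. R. S. Varadhan, {\it Limit theorems for random walks on Lie groups}, Sankhy\=a Ser. A {\bf 35} (1973).

\bibitem[Va13]{Va13} P. Varj\'u, {\it Random walks in compact groups}, Doc. Math. {\bf 18} (2013).

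\bibitem[Va19]{Va19} P. Varj\'u, {\it Absolute continuity of Bernoulli convolutions for algebraic parameters}, J. Amer. Math. Soc. {\bf 32} (2019).

\end{thebibliography}

\end{document}
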